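\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\Id}{\mathrm{Id}}

\title{A Lamperti transform on path space for multidimensional diffusions and their Euler schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a uniformly elliptic diffusion with smooth bounded coefficients is, in any dimension and without any commutation condition, the image of a Brownian motion by a map which is bi-Lipschitz for the uniform norm on every H\"older ball. The Lipschitz constant has finite moments of all orders, and the same holds for the Euler scheme with $2^n$ steps, uniformly in $n$. The It\^o map is in general far from having this property. We correct it at each dyadic scale by a transformation which preserves the Gaussian measure. Without ellipticity, we construct a single measure-preserving transformation of the Wiener space after which all smooth equations have solution maps that are H\"older continuous, on sets of almost full measure, with every exponent smaller than one. Last, we exhibit an elliptic diffusion in the plane which is not a uniformly continuous image of any Brownian motion, so that the Lipschitz constant has to be random.
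\end{abstract}

\section{Introduction}

Let $X$ be the solution in $\R^d$ of the stochastic differential equation (SDE)
\begin{equation}\label{sde}
X_t=x_0+\int_0^t b(X_s)ds+\int_0^t\sigma(X_s)dW_s,\qquad t\in[0,1],
\end{equation}
where $W$ is a standard Brownian motion, of dimension $d$ unless otherwise stated. We write $X=\cI(W)$ and call $\cI$ the It\^o map. For $N=2^n$ and $t_i=i/N$, the Euler scheme starts from $x_0$ and evolves by
\begin{equation}\label{euler}
\bar X_{t_{i+1}}=\bar X_{t_i}+b(\bar X_{t_i})/N+\sigma(\bar X_{t_i})(W_{t_{i+1}}-W_{t_i}).
\end{equation}
We interpolate it affinely and write $\bar X=\bar\cI_n(W)$.

When $d=1$ and $\sigma$ is bounded away from zero, the Lamperti transform $x\mapsto\int^x dy/\sigma(y)$ turns \eqref{sde} into an equation with additive noise. For smooth bounded coefficients, $\cI$ is then bi-Lipschitz for the uniform norm, and metric questions about the law of $X$ become questions about the Wiener measure. Alfonsi, Jourdain and Kohatsu-Higa \cite{AJK1} relied on this transform to bound the pathwise Wasserstein distance between a scalar diffusion and its continuous-time Euler scheme by $CN^{-2/3+\varepsilon}$. In their sequel \cite{AJK2}, which is the starting point of the present work, they reached the order $\sqrt{\ln N}/N$ in any dimension, but for the time-marginals only. The step that they could not carry over is the one which uses the Lamperti transform (see also the discussion in Flint and Lyons \cite{FL}). Our aim is to find out what remains of this transform when $d\ge2$.

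The classical answers are negative. A change of variables which turns $\sigma$ into the identity exists only if the columns of $\sigma$ commute as vector fields, see A\"it-Sahalia \cite{AS}. This is also the condition under which Doss \cite{Doss} and Sussmann \cite{Suss} proved the continuity of $\cI$. Without it, $X$ depends on the L\'evy area of $W$, and Lyons \cite{Ly91} showed that the area has no continuous extension to any separable Banach space of paths carrying the Wiener measure. Rough path theory \cite{FV} recovers continuity by adding the area to the data.

However, $\cI$ is only one among the many maps which transport the Wiener measure to the law of $X$. Our main result is that another such map is bi-Lipschitz for the uniform norm on each ball of a H\"older space, whose exponent may be chosen arbitrarily in $(0,1/2)$. No area is needed in the data. Thus the metric content of the Lamperti transform survives in every dimension, provided that the transform acts on whole paths and that the Lipschitz constant is random. We show that the second proviso is necessary. We also prove that, without any nondegeneracy, one loses at most an arbitrarily small amount in the exponent.

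The freedom to change the driving Brownian motion has been used before to raise the order of numerical schemes. Cruzeiro, Malliavin and Thalmaier \cite{CMT} rotate the noise. Davie \cite{Da1,Da3} couples polynomial perturbations of Gaussian laws to any order for nondegenerate equations, and our key lemma owes much to this idea. Davie \cite{Da2} and Flint and Lyons \cite{FL} couple areas by the dyadic method of Koml\'os, Major and Tusn\'ady. These works compare two given laws, and do not study the regularity of a transport map. Lipschitz transport maps from a Gaussian measure have a large literature, starting with Caffarelli \cite{Caf}; see for instance \cite{MS,FMS}. The targets considered there have a density with respect to a Gaussian measure, whereas the law of $X$ is in general singular with respect to the Wiener measure. To our knowledge, no Lipschitz representation was known for general noncommuting coefficients.

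The results are stated in Section \ref{sec:main}. Section \ref{sec:heur} explains the mechanism informally, and Section \ref{sec:rig} contains the proof in the elliptic case. It is carried out on the Euler scheme, and requires neither density estimates nor rough paths. Degenerate equations are treated in Section \ref{sec:deg} and the counterexample in Section \ref{sec:no}. The proof of the key lemma and two integrability results are postponed to Section \ref{sec:tech}.

\subsection*{Notations}
\begin{itemize}
\item $|\cdot|$ is the Euclidean norm or the associated operator norm. $C^\infty_b$ is the class of smooth functions which are bounded along with each of their derivatives.
\item $\cC_x$ is the set of continuous paths on $[0,1]$ starting from $x$, and $\|\cdot\|$ is the uniform norm. We set $[w]_\alpha=\sup_{s<t}|w_t-w_s|/(t-s)^\alpha$ and $\cC^\alpha_x=\{w\in\cC_x:[w]_\alpha<\infty\}$. A H\"older ball is a set $\{w\in\cC_x:[w]_\alpha\le R\}$.
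\item $\cW_p(Y,\tilde Y)$ is the $p$-Wasserstein distance, for $\|\cdot\|$, between the laws of two processes.
\item A dyadic interval $I=[s_I,t_I]$ of level $k$ has length $h_I=h_k=2^{-k}$, midpoint $u_I$, left half $I'$ and right half $I''$. For a path $w$, we set $w_I=w_{t_I}-w_{s_I}$. The letters $I,J$ denote dyadic intervals, and $J\subset I$ includes the case $J=I$.
\item $\pi_nw$ is the piecewise affine interpolation of $w$ on the grid with step $h_n$. We recall that $[\pi_nw]_\alpha\le3[w]_\alpha$ and $[w]_\alpha\le C_\alpha\sup_I|w_I|h_I^{-\alpha}$.
\item The constants $c,C\in(0,\infty)$ may change from line to line.
\end{itemize}

\section{The main results}\label{sec:main}

\begin{thm}\label{main}
Suppose that
\begin{itemize}
\item $b$ and $\sigma$ belong to $C_b^\infty$,
\item $\sigma\sigma^*\ge\underline a\,\Id$ on $\R^d$ for some $\underline a>0$.
\end{itemize}
Let $\alpha\in(0,1/2)$. There is a bijection $\Phi:\cC_0^\alpha\to\cC_{x_0}^\alpha$ such that $\Phi(W)$ has the same law as $X$ and
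\begin{equation}\label{bilip}
\forall w,v\in\cC^\alpha_0,\qquad \frac{\|w-v\|}{L(w)\vee L(v)}\le\|\Phi(w)-\Phi(v)\|\le\big(L(w)\vee L(v)\big)\|w-v\|.
\end{equation}
Here $L:\cC_0^\alpha\to[1,\infty)$ is convex, bounded on H\"older balls, and $\E[L(W)^p]<\infty$ for all $p\ge1$. Moreover, for $R\ge2$, both $\Phi$ and $\Phi^{-1}$ send the H\"older ball of radius $R$ into that of radius $CR^C$, and $\Phi^{-1}$ is $CR^C$-Lipschitz for $\|\cdot\|$ on the ball of radius $R$. Neither $L$ nor $C$ depends on $x_0$.
\end{thm}

The map $\Phi^{-1}$ plays the part of the Lamperti transform. Theorem \ref{main} is the limit of the following statement about the Euler scheme.

\begin{thm}\label{maineuler}
Under the same hypotheses, there is for each $n$ a smooth diffeomorphism $\Psi_n$ of $\pi_n\cC_0$ which preserves the law of $\pi_nW$ and has the following property. The map $\Phi_n=\bar\cI_n\circ\Psi_n\circ\pi_n$ satisfies \eqref{bilip} with $\|w-v\|$ replaced by $\|\pi_nw-\pi_nv\|$, and with the function $L$ of Theorem \ref{main}, which does not depend on $n$.
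\end{thm}

In particular $\Phi_n(W)$ has exactly the law of $\bar X$. The transformation $\Psi_n$ is explicit: it consists of $N-1$ flows of compactly supported vector fields on $\R^{2d}$.

\begin{cor}
Under the same hypotheses:
\begin{enumerate}
\item Let $p\ge1$, let $Y,\tilde Y$ have paths in $\cC_0^\alpha$, and suppose that $\kappa=\E^{1/2p}[L(Y)^{2p}+L(\tilde Y)^{2p}]$ is finite. Then
$$\cW_p(\Phi(Y),\Phi(\tilde Y))\le\kappa\,\cW_{2p}(Y,\tilde Y)\quad\text{and}\quad\cW_p(Y,\tilde Y)\le\kappa\,\cW_{2p}(\Phi(Y),\Phi(\tilde Y)).$$
\item For all $p,\lambda\ge1$, the law of $X$ is within $C_p\lambda^{-p}$ in total variation of the image of the Wiener measure by a map which is $\lambda$-Lipschitz on the whole of $\cC_0$.
\end{enumerate}
\end{cor}
\begin{proof}
The first point is \eqref{bilip} combined with the Cauchy--Schwarz inequality. A Lipschitz map from a subset of a metric space to $C([0,1],\R)$ extends to the whole space with a constant at most twice as large (Lindenstrauss, with Kalton's constant \cite{Kal}). For the second point, extend in this way each coordinate of the restriction of $\Phi$ to $\{L\le\lambda/(2\sqrt d)\}$, and use Markov's inequality.
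\end{proof}

We now drop the ellipticity. The change of noise can then be chosen independently of the equation.

\begin{thm}\label{deg}
For each $m\ge1$, there is a measurable transformation $\Psi$ of the $m$-dimensional Wiener space, preserving the Wiener measure, with the following property. For every $d$, every $x_0$, all $b:\R^d\to\R^d$ and $\sigma:\R^d\to\R^{d\times m}$ in $C_b^\infty$ and every $\theta\in(0,1)$, there is a finite measurable function $L$ such that, for all $w,v$ in a set of full measure,
\begin{equation}\label{hold}
\|\cI(\Psi(w))-\cI(\Psi(v))\|\le\big(L(w)\vee L(v)\big)\|w-v\|^\theta .
\end{equation}
\end{thm}

\begin{rem}
Without a change of noise, \eqref{hold} may fail for every $\theta>1/2$, even under ellipticity. Take $d=2$, $x_0=0$, $b=0$ and $\sigma(x)=\mathrm{diag}(1,2+x_1)$ for $|x_1|\le1$. On the event $\{\|W^1\|<1\}$ we have $X^2_1=2W^2_1+\int_0^1W^1dW^2$. Let $\varphi$ be the projection of $W^1$ on the Haar functions of level $k$, whose coefficients are independent and Gaussian with variance $h_k^2/12$. Set $e=\varphi/|\varphi|_{L^2}$ and $Z=\int_0^1e\,dW^2$. Replacing $W^2$ by $W^2-2Z\int_0^\cdot e$ gives another Brownian motion, at a distance of order $h_k\sqrt k$ from $W$. It changes $X^2_1$ by $2|Z||\varphi|_{L^2}$, which is of order $\sqrt{h_k}$.
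\end{rem}

In dimension one, $L$ can be taken constant in Theorem \ref{main}. This is no longer true in dimension two, whatever the construction.

\begin{thm}\label{nogo}
Let $f:\R\to[1/2,1]$ be smooth, equal to $1/2$ on $[-1/2,1/2]$ and to $1$ outside $[-1,1]$. Let $X^1=W^1$ and $X^2=\int_0^\cdot f(X^1_s)dW^2_s$. There is no $m$ for which the law of $X$ is the image of the $m$-dimensional Wiener measure by a map which is uniformly continuous for the uniform norms.
\end{thm}

\begin{rem}
Let us mention what is not proved here. Our coefficients are smoother than those of \cite{AJK2} and do not depend on time. Our constructions use the whole path, so they give no adaptedness. We do not estimate the distance between the laws of $X$ and $\bar X$. We do not know whether $\theta=1$ is possible in Theorem \ref{deg}, nor whether $L$ can be made bounded on the balls of the uniform norm in Theorem \ref{main}.
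\end{rem}

\section{Heuristic proof of the main result}\label{sec:heur}

This section only serves as a guide, and nothing in it is used afterwards.

\subsection{The source of the instability}
A path $w$ is described by $w_1$ and the details $\zeta_I=w_{I'}-w_{I''}$, which are independent under the Wiener measure. Consider an interval of length $h$ with increment $\xi$ and detail $\zeta$. Two Euler steps of length $h/2$ lead from $x$ to
\begin{equation}\label{two}
x+\sigma(x)\xi+b(x)h+\frac14\sum_{i=1}^d\big(\sigma(x)(\xi+\zeta)\big)_i\,\partial_i\sigma(x)(\xi-\zeta)+\dots
\end{equation}
The derivative with respect to $\zeta$ is of order $\sqrt h$. A perturbation of $w$ of size $\varepsilon$ can move each of the $1/h$ details at this scale by $\varepsilon$, and therefore the terminal value by $\varepsilon/\sqrt h$.

\subsection{Two steps as one}
We would like the left-over dependence on $\zeta$ to be much smaller than $h$. Since $\sigma(x)$ is invertible, the part of the quadratic term in \eqref{two} which is centered in $\zeta$ can be cancelled by a small displacement of $\xi$. This displacement alone changes the Gaussian law of $(\xi,\zeta)$. But because it is centered in $\zeta$, the change can be compensated exactly by a displacement of $\zeta$, which affects \eqref{two} only at the next order. Repeating this, we find a measure-preserving map of $(\xi,\zeta)$ after which the two steps equal a single step $F(x,\xi)$, up to any prescribed order. The same operation can then be applied to two steps of $F$, and so on up to the interval $[0,1]$.

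\subsection{The summation over the scales}
The increment of the scheme over a dyadic interval $I$ now responds to a perturbation $\dot w$ essentially by $\sigma(x_{s_I})\dot w_I$. The interval $[0,t]$ is a union of at most $n$ dyadic intervals of different lengths. Adding the absolute values would cost a factor $n$. Instead, we replace $\sigma(x_{s_I})$ by $\sigma(x_t)$, at a summable cost, and the sum telescopes to $\sigma(x_t)\dot w_t$. This resembles the paraproduct estimates of Gubinelli, Imkeller and Perkowski \cite{GIP}.

The expansions are useless on intervals where the increments are abnormally large, so we switch the corrections off there. This can be done without losing the exact preservation of the measure. These intervals are responsible for the randomness of $L$.

\section{A rigorous proof of Theorems \ref{main} and \ref{maineuler}}\label{sec:rig}

\subsection{Strategy of the proof}

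In this section the constants depend only on $d,\alpha,b,\sigma$. We set $r_k=h_k^{\alpha/2}$, $r_I=h_I^{\alpha/2}$ and, for $w\in\cC_0^\alpha$,
$$e_I=r_Ih_I^2+\Big(|w_{I'}|-\frac{r_I}8\Big)^++\Big(|w_{I''}|-\frac{r_I}8\Big)^+,\qquad \bar e_I=\sum_{J\subset I}e_J,\qquad\cN(w)=\sum_Ie_I .$$
The function $\cN$ is convex. If $R=2+[w]_\alpha$, the positive parts vanish as soon as $Rr_I\le1/8$, hence at all levels beyond $C\ln R$. It follows that
\begin{equation}\label{sums}
\cN(w)\le\sum_I\frac{e_I}{r_I}\le CR^C,\qquad\bar e_I\le CR^Ch_I^2 .
\end{equation}
By ellipticity, $\bar\cI_n$ is a diffeomorphism from $\pi_n\cC_0$ onto $\pi_n\cC_{x_0}$. We will prove the following estimates, in which $C$ does not depend on $n$.

\begin{prop}\label{prop}
There are smooth diffeomorphisms $\Psi_n$ of $\pi_n\cC_0$ preserving the law of $\pi_nW$ such that $\Phi_n=\bar\cI_n\circ\Psi_n\circ\pi_n$ and $\Lambda_n=(\bar\cI_n\circ\Psi_n)^{-1}\circ\pi_n$ satisfy
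\begin{align}
&[\Phi_n(w)]_\alpha\le CR^C,&&\|D\Phi_n(w)\dot w\|\le CR^Ce^{C\cN(w)}\|\pi_n\dot w\|&&\text{with }R=2+[w]_\alpha,\label{direct}\\
&[\Lambda_n(x)]_\alpha\le CR^C,&&\|D\Lambda_n(x)\dot x\|\le CR^C\|\dot x\|&&\text{with }R=2+[x]_\alpha.\label{inverse}
\end{align}
\end{prop}

The two theorems follow from it. Set $L(w)=\exp(C(1+[w]_\alpha+\cN(w)))$ with $C$ large. This function is convex and bounded on H\"older balls. By Fernique's theorem and Lemma \ref{expmom}, $L(W)$ has all its moments. Integrating the derivative bounds along segments gives Theorem \ref{maineuler}.

H\"older balls are convex, and compact for $\|\cdot\|$. On each of them the maps $\Phi_n$, and likewise the maps $\Lambda_n$, are uniformly Lipschitz with values in a fixed H\"older ball. By Ascoli's theorem and a diagonal argument, they converge along a subsequence, uniformly on each ball, to maps $\Phi$ and $\Lambda$ with the same H\"older and Lipschitz bounds. From $\Lambda_n\circ\Phi_n=\pi_n$ and $\Phi_n\circ\Lambda_n=\pi_n$ we get $\Lambda=\Phi^{-1}$. Last, $\Phi_n(W)$ has the law of the Euler scheme, which converges in law to $X$, and it tends almost surely to $\Phi(W)$ along the subsequence. This proves Theorem \ref{main}.

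\subsection{The change of noise}

The construction rests on the next lemma, proved in Section \ref{sec:key}. We write $y=(\xi,\zeta)\in\R^d\times\R^d$.

\begin{lem}[Key lemma]\label{key}
For each $n$, there are smooth maps $F_k(x,\xi)\in\R^d$, $0\le k\le n$, and $S_k(x,y)\in\R^{2d}$, $0\le k<n$, with the following properties, where $C$ depends neither on $n$ nor on $k$.
\begin{enumerate}
\item[(a)] $S_k(x,\cdot)$ is a diffeomorphism which preserves the centered Gaussian law with covariance $h_k\Id$. If $S$ denotes $S_k$ or its inverse in $y$, then
$$|S-y|+|\partial_xS|+r_k|\partial_yS-\Id|\le Cr_k^2 .$$
\item[(b)] We have $|F_k(x,0)-x|\le Ch_k$ and
$$|\partial_xF_k-\Id|+|\partial_x^2F_k|\le Cr_k,\qquad|\partial_\xi F_k|+|\partial_x\partial_\xi F_k|\le C.$$
If $|\xi|\le r_k$, then $|\partial_\xi F_k(x,\xi)-\sigma(x)|\le Cr_k$.
\item[(c)] Define $\cE_n(x,y)=x+\sigma(x)\xi+b(x)h_n-F_n(x,\xi)$ and, for $k<n$,
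$$\cE_k(x,y)=F_{k+1}\big(F_{k+1}(x,\xi'),\xi''\big)-F_k(x,\xi),\quad\text{where }(\xi'+\xi'',\xi'-\xi'')=S_k(x,y).$$
Then
$$|\cE_k|+|\partial_x\cE_k|+r_k|\partial_y\cE_k|\le\begin{cases}Cr_kh_k^2&\text{if }|y|\le r_k,\\ C(r_k+|\xi|)&\text{in all cases.}\end{cases}$$
\end{enumerate}
\end{lem}

We fix $n$, and from now on in this section $I$ and $J$ have level at most $n$. Given $w$, let $\zeta_I=w_{I'}-w_{I''}$. We define modified increments $\xi_I$ and values $x_t$ on the grid, starting from $x_0$ and $\xi_{[0,1]}=w_1$, by applying to $[0,1]$ the following recursive procedure. It treats an interval $I$ of level $k$ for which $x_{s_I}$ and $y_I=(\xi_I,\zeta_I)$ are known.
\begin{itemize}
\item If $k=n$, set $x_{t_I}=x_{s_I}+\sigma(x_{s_I})\xi_I+b(x_{s_I})h_n$.
\item If $k<n$, define $\xi_{I'}$ and $\xi_{I''}$ by
\begin{equation}\label{split}
(\xi_{I'}+\xi_{I''},\,\xi_{I'}-\xi_{I''})=S_k(x_{s_I},y_I).
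\end{equation}
Then treat $I'$, which provides $x_{u_I}$, and after that treat $I''$.
\end{itemize}
We let $\Psi_n(\pi_nw)$ be the element of $\pi_n\cC_0$ whose increments at level $n$ are the $\xi_I$. Thus the affine interpolation of $x$ is $\Phi_n(w)$.

The map $\Psi_n$ is a diffeomorphism. Indeed the $\xi_I$ of level $n$ determine $x$, and \eqref{split} can then be inverted from the fine levels to the coarse ones.

To see that it preserves the Gaussian law, we check the following claim by descending induction on the level of $I$. Suppose that $x_{s_I}$ is fixed and that $\xi_I$ and the $\zeta_J$, $J\subset I$, are independent centered Gaussian vectors with covariances $h_I\Id$ and $h_J\Id$. Then the $\xi_J$ with $J\subset I$ of level $n$ are independent centered Gaussian vectors with covariance $h_n\Id$. This is trivial at level $n$. At a lower level, (a) shows that $\xi_{I'}$ and $\xi_{I''}$ are Gaussian with covariance $\frac12h_I\Id$, and independent of each other and of the finer details. We apply the claim to $I'$. We then apply it to $I''$ conditionally on the inputs of $I'$, which determine $x_{u_I}$.

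\subsection{Proof of Proposition \ref{prop}}

We first derive inequalities which serve for both directions. A dot denotes the derivative with respect to $w$ in a direction $\dot w\in\pi_n\cC_0$.

\paragraph{Two recursions on the dyadic tree.}
Let $\delta_I=\xi_I-w_I$, so that $\delta_{[0,1]}=0$. The increments of $w$ on the halves of $I$ are $(w_I\pm\zeta_I)/2$. If $J$ is one of these halves, \eqref{split} and (a) give
\begin{equation}\label{delta}
|\delta_J|\le\tfrac12|\delta_I|+Cr_I^2,\qquad|\dot\delta_J|\le\tfrac12|\dot\delta_I|+Cr_I\big(|\dot y_I|+|\dot x_{s_I}|\big).
\end{equation}
Since $r_k^2=2^{-\alpha k}$ with $\alpha<1$, the first inequality yields
\begin{equation}\label{delta2}
|\xi_I-w_I|\le Cr_I^2 .
\end{equation}
Next, for $I$ of level $k$, set $\cE_I=\cE_k(x_{s_I},y_I)$ and define $\rho_I$ by
\begin{equation}\label{rho}
x_{t_I}=F_k(x_{s_I},\xi_I)+\rho_I .
\end{equation}
At level $n$ we have $\rho_I=\cE_I$. For $k<n$, using \eqref{rho} on both halves,
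$$\rho_I=\cE_I+\rho_{I''}+F_{k+1}(x_{u_I},\xi_{I''})-F_{k+1}(x_{u_I}-\rho_{I'},\xi_{I''}).$$
By (b), the last difference is at most $(1+Cr_I)|\rho_{I'}|$, and its derivative is at most
$$(1+Cr_I)|\dot\rho_{I'}|+C|\rho_{I'}|\big(r_I|\dot x_{u_I}|+|\dot\xi_{I''}|\big).$$
As $\prod_k(1+Cr_k)<\infty$, we obtain
\begin{equation}\label{rho2}
|\rho_I|\le C\sum_{J\subset I}|\cE_J|,\qquad|\dot\rho_I|\le C\sum_{J\subset I}\Big(|\dot\cE_J|+|\rho_{J'}|\big(r_J|\dot x_{u_J}|+|\dot\xi_{J''}|\big)\Big),
\end{equation}
where the term containing $\rho_{J'}$ is absent at level $n$. Differentiating \eqref{rho} also gives
\begin{equation}\label{incr}
\big|\dot x_I-\partial_\xi F_k(x_{s_I},\xi_I)\dot\xi_I\big|\le Cr_I|\dot x_{s_I}|+|\dot\rho_I| .
\end{equation}
For a grid time $t>0$, the binary expansion of $t$ gives a partition $\mathcal B(t)$ of $[0,t]$ into dyadic intervals with strictly increasing levels. Note that $t-s_I\le2h_I$ for $I\in\mathcal B(t)$, and that $\sum_{I\in\mathcal B(t)}r_I\le C$.

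\paragraph{The estimates for $\Phi_n$.}
Let $R=2+[w]_\alpha$ and $\|\dot w\|=1$. We claim that, at the point $(x_{s_I},y_I)$,
\begin{equation}\label{defect}
|\cE_k|+|\partial_x\cE_k|+r_I|\partial_y\cE_k|\le Ce_I .
\end{equation}
This is clear from (c) if $|y_I|\le r_I$. Otherwise, since $|\xi_I|\le e_I+Cr_I$ by \eqref{delta2}, it is enough to show that $r_I\le Ce_I$. If $|w_{I'}|\vee|w_{I''}|\ge r_I/4$, then $e_I\ge r_I/8$. If not, then $r_I<|y_I|\le r_I/2+Cr_I^2$, so the level of $I$ is bounded by a constant and $e_I\ge r_Ih_I^2\ge cr_I$.

From \eqref{rho2} and \eqref{defect} we get $|\rho_I|\le C\bar e_I$. Moreover $|\xi_I|\le CRh_I^\alpha$ by \eqref{delta2}. With \eqref{rho}, (b) and \eqref{sums}, this gives $|x_I|\le CR^Ch_I^\alpha$, hence $[x]_\alpha\le CR^C$.

We turn to the derivative. Let $U(t)=\max_{s\le t}|\dot x_s|$. We insert $|\dot y_I|\le|\dot\delta_I|+6$ in \eqref{delta} and iterate along the ancestors of $I$, whose left endpoints do not exceed $s_I$. This gives
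\begin{equation}\label{dxi}
|\dot\xi_I-\dot w_I|\le Cr_I(1+U(s_I)),\qquad|\dot y_I|\le C(1+r_IU(s_I)).
\end{equation}
Set $c_J=e_J+r_J\bar e_J$. By \eqref{rho2}, \eqref{defect} and \eqref{dxi},
$$|\dot\rho_I|\le C\sum_{J\subset I}c_J\Big(U(t_J-h_n)+\frac1{r_J}\Big).$$
An interval of level $k$ is contained in $k+1\le C/r_k$ dyadic intervals, one of each level up to $k$. Exchanging the sums and using \eqref{sums}, we see that
$$\sum_Jc_J\le C\cN(w),\qquad\sum_J\frac{c_J}{r_J}\le CR^C.$$

By (b), whether $|\xi_I|\le r_I$ or not,
$$|\partial_\xi F_k(x_{s_I},\xi_I)-\sigma(x_{s_I})|\le C(r_I+|\xi_I|/r_I)\le CRr_I.$$
For $I\in\mathcal B(t)$, the bound on $[x]_\alpha$ gives $|\sigma(x_{s_I})-\sigma(x_t)|\le CR^Cr_I$. Therefore \eqref{incr} and \eqref{dxi} yield
$$|\dot x_I-\sigma(x_t)\dot w_I|\le CR^Cr_I+Cr_IU(s_I)+|\dot\rho_I|.$$
When we sum over $I\in\mathcal B(t)$, the terms $\sigma(x_t)\dot w_I$ add up to $\sigma(x_t)\dot w_t$, which is bounded. Thus
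\begin{equation}\label{pregron}
|\dot x_t|\le CR^C+C\sum_{I\in\mathcal B(t)}r_IU(s_I)+C\sum_{J\subset[0,t]}c_JU(t_J-h_n).
\end{equation}
Choose a constant $k_1$ such that the levels beyond $k_1$ contribute at most $U(t)/2$ to the middle term. For the other levels we have $r_I\le Cc_I$, so their contribution is dominated by the last term. The resulting bound is nondecreasing in $t$, and we deduce
$$U(t)\le CR^C+C\sum_{J:\,t_J\le t}c_JU(t_J-h_n).$$
The discrete Gronwall lemma gives $U(1)\le CR^C\exp(C\sum_Jc_J)$, which completes the proof of \eqref{direct}.

\paragraph{The estimates for $\Lambda_n$.}
We may suppose that $x=\pi_nx$, $\dot x=\pi_n\dot x$ and $\|\dot x\|=1$. Let $R=2+[x]_\alpha$, $w=\Lambda_n(x)$ and $\dot w=D\Lambda_n(x)\dot x$. At level $n$ we have $\zeta_I=\dot\zeta_I=0$ and $\xi_I=\sigma(x_{s_I})^{-1}(x_I-b(x_{s_I})h_n)$, so that
\begin{equation}\label{leaf}
|\xi_I|+|\dot\xi_I-\sigma(x_{s_I})^{-1}\dot x_I|\le CRr_I^2 .
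\end{equation}
Let $C_1\ge1$ be a large constant and $\varepsilon_0\le1$ a small one. Let $k_0$ be the first integer such that $C_1Rr_{k_0}\le\varepsilon_0$. We show by descending induction that, at the levels $k_0\le k\le n$,
\begin{equation}\label{fine}
|y_I|\le r_I,\qquad|\xi_I|\le C_1Rr_I^2,\qquad|\dot\xi_I-\sigma(x_{s_I})^{-1}\dot x_I|\le C_1r_I .
\end{equation}
During this induction, $C$ does not depend on $C_1$ or $\varepsilon_0$. At level $n$, \eqref{fine} follows from \eqref{leaf}. Suppose that it holds for all $J\subsetneq I$. These intervals then satisfy $|\xi_J|\le\varepsilon_0r_J$ and $|\dot\xi_J|\le C$. Inverting \eqref{split} with the help of (a), we get $|y_I|\le2\varepsilon_0r_I+Cr_I^2\le r_I$, and $|\dot y_J|\le C$ for all $J\subset I$. The first case of (c) now applies to every $J\subset I$, and \eqref{rho2} gives $|\rho_I|+|\dot\rho_I|\le Ch_I^2$. By \eqref{rho}, \eqref{incr} and (b),
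$$|x_I-\sigma(x_{s_I})\xi_I|\le Cr_I^2,\qquad|\dot x_I-\sigma(x_{s_I})\dot\xi_I|\le Cr_I .$$
Since $\sigma^{-1}$ is bounded and $|x_I|\le Rr_I^2$, this implies \eqref{fine} for $I$ if $C_1$ is large enough.

There remain at most $k_0\le C\ln R$ levels, on which $r_I\ge c/R$. Each inversion of \eqref{split} multiplies the bound on $1+|\xi_I|+|\dot y_I|$ by at most a constant. Starting from \eqref{fine}, or from \eqref{leaf} if $n<k_0$, we find $|\xi_I|+|\dot y_I|\le CR^C$ on these levels. Hence, at all levels,
$$|\xi_I|\le CR^Cr_I^2,\qquad|\dot y_I|\le CR^C,\qquad|\dot\xi_I-\sigma(x_{s_I})^{-1}\dot x_I|\le CR^Cr_I .$$
The first bound and \eqref{delta2} give $[w]_\alpha\le CR^C$. The second one and \eqref{delta} give $|\dot\xi_I-\dot w_I|\le CR^Cr_I$. With the third one and the H\"older continuity of $x$, we obtain
$$|\dot w_I-\sigma(x_t)^{-1}\dot x_I|\le CR^Cr_I,\qquad I\in\mathcal B(t).$$
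Summing over $\mathcal B(t)$, we conclude that $|\dot w_t-\sigma(x_t)^{-1}\dot x_t|\le CR^C$. This proves \eqref{inverse} and the proposition.\qed

\section{Proof of Theorem \ref{deg}}\label{sec:deg}

Without ellipticity, the areas cannot be absorbed in the increments. We use instead the classical fact that $\int B^idB^j$ is a Wiener integral conditionally on $B^i$. We expand $B^j$ in a basis of the type introduced by Alpert \cite{Alp}, in which the previous coordinates take the place of the polynomials. The area over an interval then involves only the coefficients of $B^j$ attached to larger intervals.

\paragraph{The construction.}
Let $1\le j\le m$. Cutting $[0,1]$ into $j$ equal parts and rescaling the increments, we turn the coordinate $w^j$ into a $j$-dimensional Brownian motion $\hat w$. The vectors $Z_*=\hat w_1$ and $Z_I=h_I^{-1/2}(\hat w_{I'}-\hat w_{I''})$ are independent and standard Gaussian in $\R^j$. We omit the index $j$ from these notations and the following ones.

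Suppose that independent Brownian motions $B^1,\dots,B^{j-1}$ have been built from $w^1,\dots,w^{j-1}$. Consider the functions with values in $\R^j$ and $\R^{2j}$
$$f_I=\mathbf 1_I\Big(1,\frac{B^1-B^1_{s_I}}{\sqrt{h_I}},\dots,\frac{B^{j-1}-B^{j-1}_{s_I}}{\sqrt{h_I}}\Big),\qquad g_I=(f_I,\mathbf 1_{I'}f_I),$$
and the matrix $\Gamma_I=h_I^{-1}\int_Ig_Ig_I^*dt$. Its law does not depend on $I$, and $\Gamma_I^{-1}$ has moments of all orders by Lemma \ref{gram}. Write $\Gamma_I=T_IT_I^*$ with $T_I$ lower triangular with positive diagonal, and let $(\phi_I,\psi_I)=h_I^{-1/2}T_I^{-1}g_I$ be the Gram--Schmidt orthonormalization of $g_I$.

Let $V_I\subset L^2[0,1]$ be spanned by the components of $f_I$. The components of $\phi_I$ form an orthonormal basis of $V_I$, and those of $\psi_I$ one of the orthogonal complement of $V_I$ in $V_{I'}\oplus V_{I''}$. Since $\mathbf 1_I\in V_I$, the components of $\phi_{[0,1]}$ and of all the $\psi_I$ form an orthonormal basis of $L^2[0,1]$. Therefore
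\begin{equation}\label{series}
B^j_t=\int_0^t\phi_{[0,1]}\cdot Z_*\,ds+\sum_I\int_0^t\psi_I\cdot Z_I\,ds
\end{equation}
is a Brownian motion conditionally on $w^1,\dots,w^{j-1}$. We set $\Psi(w)=(B^1,\dots,B^m)$. This map preserves the Wiener measure.

Let $\bB^l_{s,t}$ be the tensor of the iterated Stratonovich integrals of order $l$ of $(t,B_t)$ over $[s,t]$. By the Borel--Cantelli lemma and the H\"older regularity of the Brownian rough path, the variables
$$\|w\|,\qquad\sup_Ih_I^\gamma\big(|Z_I|+\|f_I\|+|\Gamma_I^{-1}|\big),\qquad\sup_{s<t}\frac{|\bB^l_{s,t}|}{(t-s)^{l/2-\gamma}}$$
are almost surely finite for all $j,l$ and all rational $\gamma>0$. They are countably many. Up to a null set, the Wiener space is thus an increasing union of a sequence of Borel sets on each of which every one of them is bounded. It suffices to prove that $\cI\circ\Psi$ is $\theta$-H\"older on such a set $G$. One then takes for $L(w)$ the H\"older constant on the first set containing $w$.

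Let $w,v\in G$ and $\varepsilon=\|w-v\|$, and let $\Delta$ denote the difference between the values of a quantity at $w$ and at $v$. We write $a_I\lesssim a'_I$ if $a_I\le C_\gamma h_I^{-\gamma}a'_I$ for every $\gamma>0$, uniformly in $I,w,v$. An estimate containing $\varepsilon^\theta$ is asserted for every $\theta\in(0,1)$, with a constant depending on $\theta$.

\paragraph{The path and its areas.}
We prove $\|\Delta B^j\|\le C\varepsilon^\theta$ by induction on $j$. The bound for the previous coordinates gives $\|\Delta g_I\|+|\Delta Z_I|\le C\varepsilon^\theta h_I^{-1/2}$. On the convex set $\{\lambda^{-1}\Id\le\Gamma\le\lambda\Id\}$, the map $\Gamma\mapsto T^{-1}$ has a Lipschitz constant which is polynomial in $\lambda$. Hence
\begin{equation}\label{wave}
\|\psi_I\cdot Z_I\|\lesssim h_I^{-1/2},\qquad\|\Delta(\psi_I\cdot Z_I)\|\lesssim\varepsilon^\theta h_I^{-1},
\end{equation}
and similarly for $\phi_{[0,1]}\cdot Z_*$. The term of index $I$ in \eqref{series} vanishes outside $I$, and its difference is $\lesssim h_I^{1/2}\wedge\varepsilon^\theta\le\varepsilon^{\theta(1-\kappa)}h_I^{\kappa/2}$ for any $\kappa\in(0,1)$. Summing over the levels completes the induction.

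For $i<j$, the function $\mathbf 1_I(B^i-B^i_{s_I})$ belongs to $V_I$. It is orthogonal to $\psi_J$ unless $J\supsetneq I$, so that almost surely
$$\int_I(B^i_t-B^i_{s_I})dB^j_t=\int_I(B^i_t-B^i_{s_I})\Big(\phi_{[0,1]}\cdot Z_*+\sum_{J\supsetneq I}\psi_J\cdot Z_J\Big)(t)\,dt .$$
By \eqref{wave}, the difference of this integral is $\lesssim\varepsilon^\theta h_I^{1/2}$. The same is clearly true of $\int_I(B^i_t-B^i_{s_I})dt$, and the symmetric part of $\bB^2$ is $\frac12\bB^1\otimes\bB^1$. We have thus shown, for $l=1,2$, that
\begin{equation}\label{levels}
|\Delta\bB^l_I|\lesssim\varepsilon^\theta h_I^{(l-1)/2}.
\end{equation}

\paragraph{The higher iterated integrals.}
We end by working with a rough path metric of high order, a device also used in \cite{RX,FL}. For $l\ge3$, iterating Chen's identity gives
$$\bB^l_I=\sum_{J\subset I}\sum_{i=1}^{l-1}\bB^i_{J'}\otimes\bB^{l-i}_{J''},$$
the remainder tending to zero because $l/2>1$. If \eqref{levels} holds below $l$, the difference of each term is
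$$\lesssim h_J^{l/2}\wedge\varepsilon^\theta h_J^{(l-1)/2}\le\varepsilon^{\theta(1-\kappa)}h_J^{(l-1+\kappa)/2}.$$
The last exponent exceeds one, so we may sum over $J\subset I$. This proves \eqref{levels} for all $l$.

The same interpolation gives $|\Delta\bB^l_I|\le C\varepsilon^\theta h_I^\kappa$ for some $\kappa>0$ depending on $\theta$. An interval with dyadic endpoints is a union of dyadic intervals with at most two of each level. By Chen's identity and continuity, $\sup_{s<t}|\Delta\bB^l_{s,t}|\le C\varepsilon^\theta$. Since also $|\bB^l_{s,t}|\le C(t-s)^{l/3}$, we have for every $p>3$
$$\max_{l\le p}\,\sup_{s<t}\frac{|\Delta\bB^l_{s,t}|}{(t-s)^{l/p}}\le C\varepsilon^{\theta(1-3/p)}.$$
The left-hand side is the inhomogeneous $1/p$-H\"older rough path distance. For $C_b^\infty$ vector fields, the solution of a rough differential equation is Lipschitz with respect to this distance on bounded sets of geometric rough paths \cite[Theorem 10.26]{FV}. For the lift of $(t,B_t)$, it is almost surely the Stratonovich solution \cite[Theorem 17.3]{FV}. We write \eqref{sde} in Stratonovich form and take $p$ large to conclude.\qed

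\section{Proof of Theorem \ref{nogo}}\label{sec:no}

When $X^2_1$ is very large, $X^1$ has to avoid the strip where $f<1$, and may do so in many ways. We show that the Wiener space does not have enough room for all of them.

Let $\mu$ be the $m$-dimensional Wiener measure, $(H,|\cdot|_H)$ its Cameron--Martin space, $\mathcal K$ the unit ball of $H$, and $B(g,\delta)$ the closed uniform ball. We use three classical facts, in which the constants depend on $m$ and $\delta$.
\begin{enumerate}
\item[(G1)] $\mu(B(g,\delta))\ge c\,e^{-|g|_H^2/2}$ for $g\in H$, by the Cameron--Martin formula.
\item[(G2)] $\mu(B(0,\delta)+t\mathcal K)\ge1-e^{-(t-C)^2/2}$ for $t\ge C$, by Borell's inequality \cite{Bor}.
\item[(G3)] For $0<a\le t$, the set $t\mathcal K$ is covered by at most $e^{Ct/a}$ sets of uniform diameter at most $a$, see \cite{BS}.
\end{enumerate}
Suppose that a uniformly continuous map $\Phi=(\Phi^1,\Phi^2)$ sends $\mu$ to the law of $X$. Choose $\delta>0$ such that $\|w-v\|\le\delta$ implies $\|\Phi(w)-\Phi(v)\|\le1/4$. Then $\|\Phi(w)-\Phi(v)\|\le C(1+\|w-v\|)$ for all $w,v$.

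\paragraph{An energy inequality.}
For $g\in H$, let $z(g)=\Phi^2(g)_1$ and let $\tau(g)$ be the Lebesgue measure of $\{t:|\Phi^1(g)_t|\le1/4\}$. Given $X^1$, the variable $X^2_1$ is centered Gaussian with variance $V=\int_0^1f(X^1_t)^2dt$. The event $\{\|X-\Phi(g)\|\le1/4\}$ has probability at least $\mu(B(g,\delta))$. On it, $V\le1-\frac34\tau(g)$ and $X^2_1\ge z(g)-\frac14$. By (G1) and the Gaussian tail bound,
\begin{equation}\label{energy}
\big((z(g)-\tfrac14)^+\big)^2\big(1+\tfrac34\tau(g)\big)\le|g|_H^2+C .
\end{equation}

\paragraph{A large family of almost extremal paths.}
Let $M$ be a large integer, $\ell=M^2$ and $D_i=[\frac{i-1}M+\frac1\ell,\frac iM]$ for $1\le i\le M$. For $s\in\{-1,1\}^M$, consider the event
$$A_s=\{X^2_1\ge\ell\text{ and }s_iX^1_t\ge1\text{ for all }i\text{ and }t\in D_i\}.$$
The path which starts from $0$, equals $2s_i$ on $D_i$ and is affine in the gaps has squared Cameron--Martin norm at most $16M\ell$. If $X^1$ is within distance $1$ of this path, then the conditions on $X^1$ in $A_s$ hold and $V\ge1-1/M$. As $\ell^2/M=M\ell$, we get $\PP(A_s)\ge\exp(-\ell^2/2-CM\ell)$. By (G2), the preimage of $A_s$ meets $B(0,\delta)+(\ell+CM)\mathcal K$. There is therefore $g_s\in H$ with
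$$|g_s|_H\le\ell+CM,\qquad z(g_s)\ge\ell-\tfrac14,\qquad s_i\Phi^1(g_s)\ge\tfrac34\text{ on each }D_i .$$
By the Gilbert--Varshamov bound, there are at least $e^{M/8}$ sign vectors which differ pairwise in at least $M/4$ places. Apply (G3) with $t=2\ell$ and $a$ a large enough multiple of $M$. It provides a subfamily $\Sigma$ of at least $e^{M/16}$ of these vectors such that $\|g_s-g_{s'}\|\le CM$ for $s,s'\in\Sigma$.

\paragraph{The contradiction.}
Let $s\ne s'$ in $\Sigma$. Every $g$ on the segment $[g_s,g_{s'}]$ satisfies $|g|_H\le\ell+CM$ and $z(g)\ge\ell-CM$. By \eqref{energy},
$$|g|_H^2\ge\ell^2-CM\ell\qquad\text{and}\qquad\tau(g)\le C/M .$$
The first inequality at the midpoint and the parallelogram identity give $|g_s-g_{s'}|_H\le CM^{3/2}$.

Now cut the segment into $q=\lceil\|g_s-g_{s'}\|/\delta\rceil$ equal parts. If $t\in D_i$ and $s_i\ne s'_i$, then $\Phi^1(g)_t$ changes sign along the subdivision by steps of at most $1/4$, so it lies in $[-1/4,1/4]$ at one of the $q+1$ points. Such times $t$ have measure at least $1/8$. The bound on $\tau$ gives $(q+1)C/M\ge1/8$, hence $\|g_s-g_{s'}\|\ge cM$ for large $M$.

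The points $g_s$, $s\in\Sigma$, thus lie in a translate of $CM^{3/2}\mathcal K$ and are $cM$-separated. By (G3) there are at most $e^{C\sqrt M}$ of them, which is absurd for large $M$.\qed

\section{Technical Lemmas}\label{sec:tech}

\subsection{Proof of the key Lemma \ref{key}}\label{sec:key}

We work with polynomials in $(\xi,\zeta,h)$ whose coefficients are $C_b^\infty$ functions of $x$. The coordinates of $\xi$ and $\zeta$ have weight $1$, and $h$ has weight $2$. We denote by $\E_\zeta$ the average over a centered Gaussian vector $\zeta$ with covariance $h\Id$. It preserves the weight.

\paragraph{Vector fields preserving the Gaussian law.}
To a smooth $d\times d$ matrix field $A$, we associate the vector field $V_A=(V^\xi_A,V^\zeta_A)$ on $\R^{2d}$ given by
$$(V_A^\xi)_i=\sum_l(\zeta_l-h\partial_{\zeta_l})A_{il},\qquad(V_A^\zeta)_l=-\sum_i(\xi_i-h\partial_{\xi_i})A_{il}.$$
With $G(y)=e^{-|y|^2/2h}$, we have
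$$\operatorname{div}_y(GV_A)=-h\sum_{i,l}\partial_{\xi_i}\partial_{\zeta_l}(GA_{il})+h\sum_{i,l}\partial_{\zeta_l}\partial_{\xi_i}(GA_{il})=0.$$
If $A$ has compact support in $y$, the flow of $V_A$ therefore preserves the Gaussian law with covariance $h\Id$.

Define the Hermite polynomials by $e^{\lambda\cdot\zeta-h|\lambda|^2/2}=\sum_\nu H_\nu(\zeta,h)\lambda^\nu/\nu!$. The polynomial $H_\nu$ has weight $|\nu|$, and the operator $\zeta_l-h\partial_{\zeta_l}$ raises the index $\nu_l$ by one. The products $\xi^\eta h^aH_\nu(\zeta,h)$ form a basis, and those with $\nu\ne0$ span the kernel of $\E_\zeta$. Hence every $\R^d$-valued polynomial of weight $j$ in this kernel equals $V_A^\xi$ for some $A$ of weight $j-1$. We fix a linear choice of $A$. Both components of $V_A$ then have weight $j$.

\paragraph{The polynomial steps.}
Fix an integer $K\ge4/\alpha$, so that $r_k^K\le h_k^2$. We construct, for $m\ge0$,
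$$P^m(x,\xi,h)=x+\sum_{j=1}^Kp^m_j(x,\xi,h),\qquad A^m(x,y,h)=\sum_{j=2}^KA^m_j(x,y,h),$$
where $p_j^m$ has weight $j$, $A^m_j$ has weight $j-1$ and $p_1^m=\sigma(x)\xi$. The map $P^m$ stands for $2^m$ Euler steps of total length $h$, and $P^0=x+\sigma(x)\xi+b(x)h$. Let
$$Q^m(x,y,h)=P^m\Big(P^m\big(x,\tfrac{\xi+\zeta}2,\tfrac h2\big),\tfrac{\xi-\zeta}2,\tfrac h2\Big),$$
and let $S^m(x,y,h)$ be the flow of $V_{A^m}$ at time one, which is defined for $(y,h)$ near $0$. We require that
\begin{equation}\label{match}
Q^m(x,S^m(x,y,h),h)-P^{m+1}(x,\xi,h)\quad\text{has no Taylor term of weight}\le K\text{ at }(y,h)=0 .
\end{equation}

Let $2\le j\le K$. By the integral equation of the flow, the term of weight $j$ of $S^m$ is $V_{A^m_j}$ plus a polynomial determined by the $A_i^m$, $i<j$. Since $Q^m$ begins with $x+\sigma(x)\xi$, the term of weight $j$ of $Q^m(x,S^m,h)$ is $\sigma(x)V^\xi_{A_j^m}+q^m_j$, where
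$$q^m_j=p^m_j\big(x,\tfrac{\xi+\zeta}2,\tfrac h2\big)+p^m_j\big(x,\tfrac{\xi-\zeta}2,\tfrac h2\big)+u^m_j .$$
The coefficients of $u_j^m$ are universal polynomials in those of $p_i^m$ and $A_i^m$, $i<j$, and in their derivatives in $x$. We obtain \eqref{match} by setting, successively for $j=2,\dots,K$,
\begin{equation}\label{solve}
p_j^{m+1}=\E_\zeta q_j^m,\qquad V^\xi_{A_j^m}=\sigma(x)^{-1}\big(\E_\zeta q_j^m-q_j^m\big).
\end{equation}
The second equation can be solved by the previous paragraph, since $\sigma^{-1}\in C_b^\infty$.

We claim that each derivative of each coefficient is bounded uniformly in $m$. The first equation in \eqref{solve} reads
$$p_j^{m+1}=\mathcal Tp_j^m+\E_\zeta u_j^m,\qquad\text{where }\mathcal Tp(\xi,h)=2\,\E_\zeta\,p\big(\tfrac{\xi+\zeta}2,\tfrac h2\big).$$
The generating function shows that $h^aH_\nu(\xi,h)$ is an eigenvector of $\mathcal T$ with eigenvalue $2^{1-a-|\nu|}$. When $2a+|\nu|\ge2$, this eigenvalue is at most $1/2$, except for the polynomial $h$, which has weight $2$ and eigenvalue $1$. Now
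$$u_2^m=\frac14\sum_i\big(\sigma(x)(\xi+\zeta)\big)_i\,\partial_i\sigma(x)(\xi-\zeta)$$
has mean zero when $y$ is Gaussian with covariance $h\Id$, because $\xi+\zeta$ and $\xi-\zeta$ are then independent. So $\E_\zeta u_2^m$ has no component along $h$ in this eigenbasis, and the corresponding coefficient of $p_2^m$ stays equal to $b(x)$. Every other coefficient obeys a contracting recursion whose source is bounded once the claim is known for the lower weights. The claim follows by induction on $j$.

\paragraph{The truncation.}
Let $\chi:\R_+\to[0,1]$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. We set
$$F_k(x,\xi)=x+\chi(|\xi|/r_k)\big(P^{n-k}(x,\xi,h_k)-x\big).$$
For $k<n$, we let $S_k(x,\cdot)$ be the flow at time one of $V=V_A$, with $h=h_k$ and
$$A=\chi(|y|/r_k)A^{n-k-1}(x,y,h_k).$$
Since $h_k\le r_k^2$, a truncated polynomial of weight $j$, differentiated $i$ times in $y$ and any number of times in $x$, is $O(r_k^{j-i})$. This gives (b), as well as $|F_k-x|\le Cr_k$ and
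$$|V|+|\partial_xV|+r_k|\partial_yV|\le Cr_k^2.$$
Gronwall's lemma for the flows of $\pm V$ gives (a). The second bound in (c) follows from these estimates by the chain rule.

It remains to prove the first bound in (c). For $|y|\le r_n$ we have $\cE_n=0$ near $y$. For $k$ below any fixed constant, the first bound is a consequence of the second. Let then $k<n$ be large and $|y|\le r_k$. The trajectory of $y$ stays in the ball of radius $r_k+Cr_k^2\le\sqrt2r_k$, and $|\xi'|\vee|\xi''|\le r_k<2r_{k+1}$. No truncation is active, so $\cE_k$ coincides near $y$ with the function in \eqref{match}, for $m=n-k-1$ and $h=h_k$. By the claim, this function has bounded derivatives of each order in a fixed neighborhood of $(y,h)=0$, uniformly in $x$ and $m$. Taylor's formula gives
$$|\cE_k|+|\partial_x\cE_k|+r_k|\partial_y\cE_k|\le Cr_k^{K+1}\le Cr_kh_k^2,$$
which ends the proof.\qed

\subsection{Two integrability results}

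\begin{lem}\label{expmom}
For all $\lambda>0$, $\E[e^{\lambda\cN(W)}]<\infty$.
\end{lem}
\begin{proof}
We have $\cN(W)=C+\sum_kr_kY_k$, where $Y_k$ is the sum of $2^{k+1}$ independent copies of $(|G_k|-1/8)^+$ and $G_k$ is centered Gaussian with covariance $h_{k+1}r_k^{-2}\Id\le2^{-k/2}\Id$. For every $\lambda$,
$$\E[e^{\lambda Y_k}]\le\exp\Big(2^{k+1}\E\big[e^{\lambda|G_k|}\mathbf 1_{|G_k|>1/8}\big]\Big)\le\exp\big(C_\lambda2^ke^{-c2^{k/2}}\big),$$
which is bounded in $k$. With $r=\sum_kr_k$, Jensen's inequality gives $\E[e^{\lambda\sum_kr_kY_k}]\le\sup_k\E[e^{\lambda rY_k}]$.
\end{proof}

\begin{lem}\label{gram}
Let $B$ be a standard Brownian motion, $f=(1,B)$ and $g=(f,\mathbf 1_{[0,1/2]}f)$. The matrix $\Gamma=\int_0^1gg^*dt$ is almost surely invertible, and $|\Gamma^{-1}|$ has moments of all orders.
\end{lem}
\begin{proof}
The quadratic form of $\Gamma$ at $(a,a')$ is $\int_0^{1/2}((a+a')\cdot f)^2dt+\int_{1/2}^1(a\cdot f)^2dt$. It is thus enough to treat $\int_Jff^*dt$ for each half $J$ of $[0,1]$. The entries of this matrix have all their moments. By \cite[Lemma 2.3.1]{Nua}, we only need to check that
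$$\sup_{|a|=1}\PP\Big(\int_J(a\cdot f)^2dt\le\varepsilon\Big)=O(\varepsilon^p)\quad\text{for all }p.$$
Write $a=(a_0,\bar a)$. If $|\bar a|<\varepsilon^{1/4}$ and $\varepsilon$ is small, the event forces $\|B\|\ge\varepsilon^{-1/4}/4$. Otherwise it forces $\min_{u\in\R}\int_J(\beta_t-u)^2dt\le\sqrt\varepsilon$, where $\beta=\bar a\cdot B/|\bar a|$ is a scalar Brownian motion. This minimum is an infinite sum of positive multiples of independent $\chi^2$ variables. In both cases the probability is $O(\varepsilon^p)$ for all $p$.
\end{proof}

\end{document}
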